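\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,stmaryrd,mathrsfs,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cyl}{\mathcal C}
\newcommand{\proj}{\mathscr P}
\newcommand{\p}{\mathbf p}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bD}{\mathbf D}
\newcommand{\bK}{\mathbf K}
\newcommand{\bG}{\mathbf G}
\newcommand{\be}{\mathbf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dT}{\,d\|T\|}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\supp}{supp}
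\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Minimal center manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a point where an area-minimizing current decays at a power rate to a plane of any multiplicity, we construct a center manifold which is itself a minimal surface. It is real analytic, with bounds independent of the order of contact of the sheets. It approximates their average at every scale with an error almost quadratic in their separation, and the exponent $2$ cannot be exceeded. As a consequence, the center manifold through the points of quadratic decay can be taken of class $C^{3,\vartheta}$ for every $\vartheta<1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an area-minimizing integral current of dimension $m\geq2$ in $\R^{m+n}$. Near a point where a tangent cone is a plane of multiplicity $Q$, the current consists roughly of $Q$ sheets, which may be much closer to each other than to the plane. Almgren's \emph{center manifold} \cite{Alm} is a single surface which follows the average of the sheets with an error smaller than their separation.

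De Lellis and Spadaro treated the case $Q=1$ in \cite{DS0}. Their approximation scheme is bounded in $C^{3,\vartheta}$ for a small $\vartheta>0$, and its limit is the current. They obtained the same regularity for every $Q$ in \cite{DS2}, and this is still the regularity of the center manifold in the recent work of Krummel and Wickramasekera \cite{KW4}. We show that, at a given point, the center manifold can be taken minimal.

\begin{theorem}\label{t:intro}
Let $0$ be an interior point at which $T$ has the tangent cone $Q\cur{\pi}$, where $\pi$ is a plane and $Q\geq1$. Assume that $\dist(X,\pi)=O(|X|^{1+\alpha})$ on $\supp T$ for some $\alpha>0$. Then there is a real analytic minimal $m$-manifold $M\ni0$ for which one of the following holds.
\begin{itemize}
\item[(i)] $T=Q\cur M$ near $0$.
\item[(ii)] There is $I\in(1,\infty)$ such that, in the ball of radius $r$, the maximal separation of the sheets and the maximal distance of $\supp T$ from $M$ are both $r^{I+o(1)}$, while the mean distance between $M$ and the average of the sheets is $O(r^{2I-1})$.
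\end{itemize}
\end{theorem}

The main result, Theorem \ref{t:main}, is a quantitative version. There $M$ is a graph over a fixed ball, with analytic bounds independent of $I$, and the centering estimate holds at all scales with a uniform constant. The separation of the sheets satisfies a three-ball inequality. For $Q=1$ we recover the regularity statement of \cite{DS0}, with analytic bounds in place of $C^{3,\vartheta}$ bounds. Proposition \ref{p:sharp} shows that the centering exponent is optimal up to the endpoint. Theorem \ref{t:global} gives one center manifold through many points: it is of class $C^{3,\vartheta}$ for all $\vartheta<1$ when the decay is quadratic, and of every class below $C^{2I}$ when moreover the orders of contact are at least $I$.

Several earlier works are close to this one. Brena, De Lellis and Franceschini \cite{BDF} compare a stationary varifold with minimal graphs, which they improve by adding a Jacobi field and a nonlinear correction. At almost every point they find a smooth approximating surface, which is not shown to be minimal. The preprints \cite{OA1,OA2} on stationary varifolds use minimal fits with quadratic error, as long as the height is below a fixed large power of the scale. They glue the fits into a center of high finite regularity, again not shown to be minimal. Our elementary step is of the same kind, and for large $I$ the gluing in Theorem \ref{t:global} is similar to theirs. Brena and Decio \cite{BD} prove unique continuation from a \emph{given} minimal surface. Finiteness of the order of contact goes back to \cite{Alm,DS3}, and frequency functions defined directly on the current were introduced in \cite{KW1}.

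Three ingredients are added here. The first is a cancellation which makes the error of the elementary step cubic. The second is a frequency estimate along the whole sequence of minimal graphs, which shows that the separation is essentially log-convex. The third uses this convexity to choose each Taylor coefficient of $M$ at its own scale. Unlike \cite{DS0}, we use the classical theory of the minimal surface system, but only for the comparison graphs.

Two questions are left open. We do not treat flat points without power decay; these form an $\mathcal H^{m-2}$-null set by \cite{KW1,KW2,DMS}. We also do not know whether a single $C^\infty$ manifold can serve all the points in Theorem \ref{t:global}.

\section{Preliminaries}

\subsection{Notation and assumptions}
We write $X=(x,y)\in\R^m\times\R^n$, $\proj(X)=x$ and $\pi_0=\R^m\times\{0\}$. Balls in $\R^m$ and $\R^{m+n}$ are denoted by $B_r(x)$ and $\bB_r(X)$, and $\cyl_r(x)=B_r(x)\times\R^n$. Fix $Q\geq1$, $\alpha\in(0,1]$ and $\eta\in(0,1)$. We assume that $T$ is area-minimizing in $\cyl_1$, has no boundary there, and satisfies
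\begin{equation}\tag{H}
\proj_\#T=Q\cur{B_1},\qquad \|T\|(\cyl_1)\leq(Q+1)\,\omega_m,\qquad \supp T\subset\{|y|\leq\eps_0|x|^{1+\alpha}\}.
\end{equation}
By monotonicity, $\omega_m\rho^m\leq\|T\|(\bB_\rho(X))\leq C\rho^m$ for $X\in\supp T\cap\cyl_{3/4}$ and $\rho\leq1/4$.

For a.e.\ $x$ the slice $\langle T,\proj,x\rangle$ is a finite sum $\sum_ik_i\cur{(x,y_i)}$ with $\sum_ik_i=Q$. The \emph{average} of the sheets and their scale-invariant \emph{separation} are
\[
\bar y(x):=\frac1Q\sum_ik_iy_i,\qquad
s(r):=\frac1r\sup\big\{|y-y'|:\ (x,y),(x,y')\in\supp T,\ |x|<r\big\}.
\]
Thus $r\,s(r)$ is nondecreasing and $s(r)\leq2\eps_0r^\alpha$. With $J:=\langle\vec T,dx^1\wedge\dots\wedge dx^m\rangle$,
\begin{equation}\label{e:slice}
Q\int g\cdot\bar y\,dx=\int g(x)\cdot y\,J\dT\qquad\text{for all } g\in C_c(B_1,\R^n).
\end{equation}

An exponent $\gamma=\gamma(m,n,Q)\in(0,1/8]$ is fixed in Proposition \ref{p:tilt}. We then choose $\beta\ll\min\{\gamma,\eta\}$, next $\kappa\ll\beta$, and finally $\eps_0$. The constants $c,C$ depend on $m,n,Q,\alpha,\eta$, but not on $\eps_0$. The constants $C_0$ depend only on $m,n,Q$.

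\subsection{Almgren's approximation}
The following is the only deep result on minimizing currents that we use; see \cite{Alm} and \cite[Theorem 2.4]{DS1}.

\begin{propos}\label{p:almgren}
There are $\gamma_0\in(0,1/2]$ and $\eps_1,C>0$, depending on $m,n,Q$, with the following property. Let $T'$ be area-minimizing and without boundary in $\cyl_{4r}$, with $\proj_\#T'=Q\cur{B_{4r}}$ and $\mathrm{Ex}:=r^{-m}\int_{\cyl_{4r}}|\vec T'-\vec\pi_0|^2\,d\|T'\|\leq\eps_1$. Then there are a $Q$-valued map $f$ on $B_r$ and a closed set $K\subset B_r$, over which $T'$ is the graph of $f$, such that $\mathrm{Lip}(f)\leq C\,\mathrm{Ex}^{\gamma_0}$ and
\[
|B_r\setminus K|+\Big|\|T'\|(\cyl_r)-Q\omega_mr^m-\frac12\int_{B_r}|Df|^2\Big|\leq C\,\mathrm{Ex}^{1+\gamma_0}r^m.
\]
\end{propos}

Expanding the area of the graph over $K$, we see that the mass of $T'$ over $B_r\setminus K$ is at most $C\,\mathrm{Ex}^{1+\gamma_0}r^m$. Over $K$ we have $|\vec T'-\vec\pi_0|\leq C\,\mathrm{Lip}(f)$. Hence
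\begin{equation}\label{e:flat4}
\int_{\cyl_r}|\vec T'-\vec\pi_0|^4\,d\|T'\|\leq C\,\mathrm{Ex}^{1+\gamma_0}r^m.
\end{equation}

\subsection{Minimal graphs}
For an $n\times m$ matrix $p$ set $g(p)=\Id+p^Tp$ and $F(p)=\sqrt{\det g(p)}$. Then $DF(0)=0$, $D^2F(0)=\Id$ and $D^3F(0)=0$. We call $u$ \emph{minimal} if $\dv DF(Du)=0$, or equivalently $g^{ij}(Du)\de_{ij}u=0$. The linearized operator is $L_uf=\dv(D^2F(Du)Df)$.

Let $\D_r\subset\mathbb C^m$ be the polydisc of radius $r$, and set
\begin{gather*}
\|f\|_*:=\sup\Big\{\int f\cdot g:\ g\in C_c^\infty(B_1),\ \|g\|_{C^1}\leq1\Big\}\leq\|f\|_{L^1(B_1)},\\
\Pi f:=f(x',0)+x_m\,\de_mf(x',0),\qquad x=(x',x_m).
\end{gather*}
We use the following classical facts, often in rescaled form.

\begin{lemma}\label{l:classical}
Let $u,u'$ be minimal in $B_1$, with $C^{3,1/2}$ norms at most $c$.
\begin{itemize}
\item[(i)] If $f=u-u'$, or if $f$ is a distribution with $L_uf=0$, then $f$ is smooth and $\|f\|_{C^{3,1/2}(B_{1-\tau})}\leq C\tau^{-C_0}\|f\|_*$ for $0<\tau<1$.
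\item[(ii)] $u$ and $u'$ extend holomorphically to $\D_c$, where $|u-u'|\leq C\|u-u'\|_*$.
\item[(iii)] If $f=\Pi f$ is holomorphic in $\D_1$ and $|f|\leq c$, there is a unique holomorphic solution $u_f$ of the minimal surface system in $\D_c$ with $\Pi u_f=f$. It is real if $f$ is real, and $\sup|u_f-u_{f'}|\leq C\sup|f-f'|$.
\end{itemize}
\end{lemma}

The difference $u-u'$ solves a linear system close to Laplace's. Thus (i) follows from the interior Schauder estimates and interpolation, and (ii) from the interior analytic estimates \cite[Chapter 6]{Mor}. Item (iii) is the Cauchy--Kovalevskaya theorem. Its last inequality follows from the Schwarz lemma, because $u_f$ depends holomorphically on complex parameters in $f$.

\subsection{Height and tilt relative to a minimal graph}\label{ss:S}
Rescale $T$ so that a radius $R\leq1/2$ becomes $1$, and keep the name $T$. Our local estimates assume that $u$ is minimal in $B_1$ and that, for some $0<\eps\leq\delta\leq\delta_0$, with $\delta_0=\delta_0(m,n,Q,\kappa)$ small,
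\begin{equation}\tag{S}
\|D^2u\|_{C^{1,1/2}(B_1)}\leq\delta,\qquad \supp T\cap\cyl_1\subset\{|y|\leq\delta\},\qquad\int_{\cyl_1}|w|^2\dT\leq\eps^2,
\end{equation}
where $w:=y-u(x)$. These imply $\|u\|_{L^2}\leq C\delta$, hence $\|u\|_{C^{3,1/2}}\leq C\delta$. We set $\sigma:=\eps^\kappa$ and write
\[
a\prec b\qquad\text{if}\qquad a\leq C\eps^{-C_0\kappa}\,b.
\]
Every statement involving $\sigma$ also holds, with other constants, for a fixed multiple of $\sigma$.

Extend $u$ to $\R^m$ with comparable norm and let $M$ be its graph. Let $\p$ be the nearest point projection on $M$, and set $N:=X-\p(X)$ and $\hat x:=\proj(\p(X))$. Then $|\hat x-x|\leq|N|\leq|w|\leq2|N|$. Functions and fields on $M$ are composed with $\p$ when they are evaluated on $T$.

Let $\II$ be the second fundamental form of $M$ and $A_\nu$ the shape operator in the normal direction $\nu$. Over $B_1$ we have $\tr A_\nu=0$. Let $P$ and $P_M$ be the orthogonal projections on the tangent planes of $T$ at $X$ and of $M$ at $\p(X)$. For $e$ tangent to $M$ write
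\[
Pe=(e-Se)+Ee,\qquad Se\ \text{tangent and}\ Ee\ \text{normal to } M.
\]
Since $P^2=P$, we have $S\geq0$, $E^TE=S-S^2$ and $2\tr S=|P-P_M|^2$. The oriented tilt $\theta:=|\vec T-\vec M|$ satisfies
\begin{equation}\label{e:theta}
\tr S\leq C\theta^2,\qquad|S-E^TE|+\big|\theta^2-|E|^2\big|\leq C\theta^4.
\end{equation}
From $D\p=(\Id-A_N)^{-1}P_M$ and $\tr A_N=0$ we get
\begin{gather}
\langle\vec T,\p^*\mathrm{vol}_M\rangle=\frac{1-\theta^2/2}{\det(\Id-A_N)}=1-\frac{\theta^2}2+O(\delta^2|N|^2),\label{e:jac}\\
\dv_TN=\tr S+\tr(SA_N)+O(\delta^2|N|^2).\label{e:divN}
\end{gather}

\begin{propos}\label{p:tilt}
There is $\gamma=\gamma(m,n,Q)\in(0,1/8]$ such that, under (S), for $\sigma\leq\tau\leq1/2$,
\[
\sup_{\supp T\cap\cyl_{1-\tau}}|w|\leq C\tau^{-m/2}\eps,\qquad
\int_{\cyl_{1-\tau}}\theta^2\dT\leq C\tau^{-2}\eps^2,\qquad
\int_{\cyl_{1-\sigma}}\theta^4\dT\prec\eps^{2+\gamma}.
\]
\end{propos}

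The proof is in the appendix. In particular $|\hat x-x|\prec\eps\ll\sigma$ on $\supp T\cap\cyl_{1-\sigma/4}$. An integrand containing a cutoff supported in $\{|\hat x|\leq r\}$, with $r\leq1-\sigma$, is always integrated over a cylinder $\cyl_{r'}$ with $r+\sup|N|<r'\leq1-\sigma/4$. The choice of $r'$ is then irrelevant. By the constancy theorem, $\p_\#T=Q\cur M$ over $B_{1-\sigma}$.

\section{The approximation scheme and the main theorem}

Suppose that a minimal graph $u$ is close to $T$ over some ball. The elementary step of the scheme consists of two operations, carried out in Section \ref{s:L1}:
\begin{itemize}
\item[($I_1$)] split $\bar y-u$ into a solution $f$ of $L_uf=0$ and a higher order remainder;
\item[($I_2$)] correct $u+f$ to a minimal graph $u'$ over a slightly smaller ball.
\end{itemize}
We start from $u=0$ and repeat this step. Either the distance from $T$ tends to zero before the radii do, or it is eventually governed by the separation of the sheets. Set
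\[
\delta(r):=(\eps_0r^\alpha)^{1-2\beta}.
\]
The next proposition, proved in Section \ref{s:proof}, collects what the scheme produces.

\begin{propos}\label{p:main}
Under (H), with $\eps_0$ small, one of the following holds.
\begin{itemize}
\item[(A)] $T=Q\cur{\gr u}$ in $\cyl_{2/5}$, where $u$ is minimal and $\|u\|_{C^{3,1/2}}\leq C\delta(1)$.
\item[(B)] There is a convex function $\Psi:[0,\infty)\to\R$ with the following property. For each $t\geq0$, with $r=e^{-t}$, there is a minimal $v_t:B_{r/4}\to\R^n$ such that $\|r^{-1}v_t(r\,\cdot)\|_{C^{3,1/2}}\leq C\delta(r)$ and
\begin{gather}
e^{\Psi(t)}\leq Cs(r),\qquad\sup_{\supp T\cap\cyl_{r/4}}|y-v_t(x)|\leq Cr\,e^{\Psi(t)},\label{e:B1}\\
\fint_{B_{r/4}}|\bar y-v_t|\leq Cr\,\delta(r)\,e^{(2-3\beta)\Psi(t)}.\label{e:B2}
\end{gather}
\end{itemize}
\end{propos}

\subsection{The minimal center manifold}

\begin{theorem}\label{t:main}
Assume (H), with $\eps_0$ small in terms of $m,n,Q,\alpha,\eta$. Then there is a minimal $u:B_c\to\R^n$ with
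\[
\|D^lu\|_{C^0}\leq C^{l+1}\,l!\,\eps_0\qquad\text{for all } l\geq0,
\]
such that the following hold for all $r,R\in(0,1]$ and $\vartheta\in(0,1)$:
\begin{itemize}
\item[(a)] $|y-u(x)|\leq Cr\,s(r)$ on $\supp T\cap\cyl_{cr}$;
\item[(b)] $\displaystyle\fint_{B_{cr}}|\bar y-u|\leq C\eps_0\,r^{1+\alpha}s(r)^{2-\eta}$;
\item[(c)] $s\big(\tfrac14r^\vartheta R^{1-\vartheta}\big)\leq C\,s(r)^\vartheta s(R)^{1-\vartheta}$.
\end{itemize}
Moreover, either $s=0$ on $(0,2/5]$ and $T=Q\cur{\gr u}$ in $\cyl_c$, in which case we set $I=\infty$, or there is $I\in[1+\alpha,\infty)$ with
\begin{equation}\label{e:I}
\lim_{r\to0}\frac{\log s(r)}{\log r}=I-1,\qquad s(r/4)\leq C\eps_0\,r^{I-1}.
\end{equation}
The constants $c,C$ depend only on $m,n,Q,\alpha,\eta$.
\end{theorem}

\begin{proof}
In case (A) everything follows from Lemma \ref{l:classical}(ii) with $u'=0$, since $|u|\leq\eps_0$. Assume (B). By \eqref{e:B1},
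\[
c\,s(r/4)\leq e^{\Psi(t)}\leq Cs(r)\leq C\eps_0e^{-\alpha t},\qquad r=e^{-t}.
\]
The convexity of $\Psi$ gives (c). It also shows that the slope of $\Psi$ increases to a finite limit $1-I\leq-\alpha$, which gives \eqref{e:I}.

For $k\in\mathbb N$ set
\[
r_k=e^{-k},\qquad a_k=e^{\Psi(k)},\qquad b_k=r_k\,\delta(r_k)\,a_k^{2-4\beta}.
\]
The sequence $a_k$ is decreasing, and $\sum_ka_k^\beta\leq C$. By \eqref{e:B2} and Lemma \ref{l:classical}(ii), in $\D_{cr_k}$ we have
\[
|v_k|\leq Cr_k\delta(r_k),\qquad|v_k-v_{k+1}|\leq Cb_ka_k^\beta.
\]
Let $\Pi_lv$ be the homogeneous part of degree $l$ of $\Pi v$. We measure polynomials by the sum of the moduli of their coefficients. Cauchy's inequalities give
\begin{equation}\label{e:coeff}
\|\Pi_lv_k-\Pi_lv_{k+1}\|\leq C^{l+1}\,r_k^{-l}b_k\,a_k^\beta.
\end{equation}

For fixed $l$, the sequence $i\mapsto r_i^{-l}b_i$ is log-convex. If it attains its minimum at an index $k(l)$, we set $f_l:=\Pi_lv_{k(l)}$. Otherwise it is decreasing; we then set $k(l):=\infty$ and $f_l:=\lim_i\Pi_lv_i$, which exists by \eqref{e:coeff}. In both cases, for every $k$,
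\[
r_i^{-l}b_i\leq r_k^{-l}b_k\qquad\text{for all $i$ between $k$ and $k(l)$}.
\]
Summing \eqref{e:coeff} over these indices, we obtain
\[
\|f_l-\Pi_lv_k\|\leq C^{l+1}r_k^{-l}b_k\qquad\text{for all $k$ and $l$}.
\]
Therefore, with a smaller $c$, the series $f:=\sum_lf_l$ converges in $\D_c$, and
\begin{equation}\label{e:data}
|f-\Pi v_k|\leq Cb_k\quad\text{in }\D_{cr_k},\qquad\text{for every } k.
\end{equation}

By \eqref{e:B1} and Lemma \ref{l:classical}(ii) we have $|v_0|\leq C\eps_0$ in $\D_c$. Since also $b_0\leq C\eps_0$, it follows that $|f|\leq C\eps_0$. Let $u$ be the solution with $\Pi u=f$ given by Lemma \ref{l:classical}(iii). It is bounded by $C\eps_0$ in a fixed polydisc, which gives the estimates on $D^lu$.

Now apply Lemma \ref{l:classical}(iii) at scale $cr_k$ to the data $f$ and $\Pi v_k$. By uniqueness the two solutions are $u$ and $v_k$. Hence \eqref{e:data} gives $|u-v_k|\leq Cb_k$ in $\D_{cr_k}$, with a smaller $c$ independent of $k$.

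Given $r$, choose $k$ with $r_k\leq r<e\,r_k$, so that $a_k\leq Cs(r)$. Then (a) follows from \eqref{e:B1}. By \eqref{e:B2}, the left hand side of (b) is at most
\[
Cb_k\leq Cr\,(\eps_0r^\alpha)^{1-2\beta}s(r)^{2-4\beta}\leq C\eps_0r^{1+\alpha}s(r)^{2-6\beta},
\]
where we used $s(r)\leq2\eps_0r^\alpha$. Since $6\beta\leq\eta$, this proves (b).
\end{proof}

\begin{remark}
Under the hypotheses of Theorem \ref{t:intro} we may assume $\alpha\leq1$. Then (H) holds after a rotation and a dilation. The number $I$ does not depend on $\eta$, so Theorem \ref{t:intro} follows on choosing $\eta(I-1)\leq\alpha$.

In the setting of \cite{DS0}, De Giorgi's decay \cite[Corollary 2.5]{DS0} gives (H) after a fixed dilation, with $Q=1$ and $s\equiv0$. Then (a) says that $T$ is the graph of $u$.
\end{remark}

\subsection{Optimality of the exponent}
The exponent $2-\eta$ in (b) cannot be replaced by any number larger than $2$.

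\begin{propos}\label{p:sharp}
Let $m=n=3$, $Q=2$ and $\alpha=1$. For each integer $I\geq2$ and each $\eps_0>0$ there is a current satisfying (H), with $s(r)$ comparable to $r^{I-1}$ as $r\to0$, such that every minimal $u$ defined near $0$ satisfies
\[
\liminf_{r\to0}\frac1{r^2s(r)^2}\fint_{B_r}|\bar y-u|>0.
\]
\end{propos}

\begin{proof}
Let $\psi=\mathrm{Re}(x_1+ix_2)^{I+1}$. By the Cauchy--Kovalevskaya theorem, the equation $\Delta\Phi=\det D^2\Phi$ has solutions $\Phi_\pm$ near $0$ with $\Phi_\pm=\pm\psi$ and $\de_3\Phi_\pm=-3x_1^2$ on $\{x_3=0\}$. The graphs of $D\Phi_\pm$ are special Lagrangian with the same phase, so their sum $T$ is area-minimizing \cite{HL}.

Write $\Phi_\pm=\Phi\pm\chi$. The lowest order terms of $\Phi$ and of $\chi$ are harmonic, so they are determined by the Cauchy data:
\[
\Phi=x_3^3-3x_1^2x_3+O(|x|^4),\qquad\chi=\psi+O(|x|^{I+2}).
\]
Thus $\bar y=D\Phi$, the separation is comparable to $r^{I-1}$, and a dilation of $T$ satisfies (H). Averaging the two equations, we get
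\[
\Delta\Phi-\det D^2\Phi=\mathrm{cof}(D^2\chi):D^2\Phi=-6I^2(I+1)^2(x_1^2+x_2^2)^{I-1}x_3+O(|x|^{2I}).
\]
The left hand side is $\mathrm{Im}\det(\Id+iD^2\Phi)$. The length of the mean curvature of the graph of $D\Phi$ equals that of the intrinsic gradient of $\arg\det(\Id+iD^2\Phi)$. So this mean curvature vanishes at $0$ to order exactly $2I-2$.

If the lower limit in the statement were zero, the analytic function $\bar y-u$ would be $O(|x|^{2I+1})$. The mean curvature would then be $O(|x|^{2I-1})$, a contradiction.
\end{proof}

\subsection{One center manifold for many points}
Let now $T$ be area-minimizing in an open set. We call $X$ a \emph{contact point} if there are orthonormal coordinates centered at $X$, whose horizontal plane $\pi_X$ satisfies $|\vec\pi_X-\vec\pi_0|\leq\eps_0$, in which the restriction of $T$ to $\cyl_1\cap\{|y|<1\}$ satisfies (H). Theorem \ref{t:main} provides a separation $s_X$, an order $I(X)$ and a minimal surface $M_X$. We write $M_X$ as the graph of a function $u_X$ over $\pi_0$.

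\begin{theorem}\label{t:global}
Let $I\in[1+\alpha,\infty)$, and let $\Gamma\subset\bB_c(0)$ be a nonempty compact set of contact points with $I(X)\geq I$. Set
\[
l_*:=1+\alpha+(2-\eta)(I-1).
\]
There is $\varphi:B_c\to\R^n$, whose graph contains $\Gamma$, such that $\|D\varphi\|_{C^{k-1,\vartheta}}\leq C\eps_0$ whenever $k\geq1$, $0<\vartheta<1$ and $k+\vartheta\leq l_*$. Moreover,
\begin{equation}\label{e:global}
|\varphi-u_X|\leq C\eps_0r^{1+\alpha}s_X(Cr)^{2-\eta}\quad\text{in }B_r(\proj X)\cap B_c,\qquad\text{for all }X\in\Gamma,\ r\leq2c.
\end{equation}
Here $c$ and $C$ may also depend on $I$ and $\vartheta$.
\end{theorem}

For $\alpha=1$ we have $l_*\to2I\geq4$ as $\eta\to0$.

\begin{proof}
We first claim that, if $X,X'\in\Gamma$ and $|X-X'|\leq r$ with $r$ small, then
\begin{equation}\label{e:compare}
|D^l(u_X-u_{X'})|\leq C_l\,\eps_0r^{1+\alpha-l}s_X(Cr)^{2-\eta}\quad\text{in }B_r(\proj X),\qquad\text{for all } l\geq0.
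\end{equation}
Rescale by $1/r$, and set $\delta=C\eps_0r^\alpha$ and $h=Cs_X(Cr)$, with $C$ large. In $\bB_{100}(X)$ the support of $T$ is within $C\delta$ of both affine tangent planes, so $|\vec\pi_X-\vec\pi_{X'}|\leq C\delta$.

By Theorem \ref{t:main}(a), $\supp T$ is within $Ch$ of $M_X$ in a large ball. This bounds $s_{X'}$ by $Ch$ at a large multiple of the scale $r$. Theorem \ref{t:main}(a) at $X'$ then shows that $\supp T$ is within $Ch$ of $M:=M_{X'}$ in $\bB_{100}(X)$. If $h=0$ the claim follows. Otherwise Proposition \ref{p:tilt} gives $\int_{\bB_{20}(X)}\theta^2\dT\leq Ch^2$, where $\theta$ is the tilt relative to $M$.

Use either of the two coordinate systems attached to $X$ and $X'$, and write $M=\gr\hat u$ in it. Then $\|D\hat u\|_{C^1}\leq C\delta$. On $\supp T$ we have, with $N=(N_x,N_y)$,
\begin{gather*}
x=\hat x+O(\delta|N|),\qquad y-\hat u(x)=N_y-D\hat u(\hat x)N_x+O(\delta|N|^2),\\
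J=\langle\vec M,dx^1\wedge\dots\wedge dx^m\rangle+O(\delta\theta+\theta^2).
\end{gather*}
Since $h\leq C\delta$, \eqref{e:slice} gives, for $g\in C^1_c$ supported in a ball of radius $15$,
\[
Q\int g\cdot(\bar y-\hat u)\,dx=\int V_g\cdot N\dT+O(\delta h^2\|g\|_{C^1}).
\]
Here $V_g$ is a normal field on $M$. It is obtained from $g$ by a pointwise linear isomorphism which, together with its inverse, is bounded in $C^1$.

The integral on the right does not depend on the coordinates. In the coordinates of $X'$, Theorem \ref{t:main}(b) bounds the left hand side by $C\delta h^{2-\eta}\|g\|_{C^1}$. Hence the same bound holds in the coordinates of $X$, for $g$ supported in $B_{10}$. We combine it with Theorem \ref{t:main}(b) at $X$ and with Lemma \ref{l:classical}(i). It follows that $M_X$ and $M_{X'}$ are within $C\delta h^{2-\eta}$ of each other in $\bB_4(X)$. Interior estimates for $u_X-u_{X'}$ now give \eqref{e:compare}.

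By (H), $\proj$ is bi-Lipschitz on $\Gamma$. Let $\{\chi_L\}$ be the partition of unity associated with the Whitney cubes $L$ of $\R^m\setminus\proj\Gamma$, as in \cite[Chapter VI]{St}. Choose $X_L\in\Gamma$ with $\proj X_L$ closest to $L$. Define
\[
\varphi:=\sum_L\chi_L\,u_{X_L}\quad\text{off }\proj\Gamma,\qquad\varphi(\proj X):=u_X(\proj X)\quad\text{for }X\in\Gamma.
\]
Since $\varphi$ is a convex combination of the $u_{X_L}$, \eqref{e:global} follows from \eqref{e:compare}.

By \eqref{e:I}, the right hand side of \eqref{e:compare} is at most $C_l\eps_0r^{l_*-l}$. Let $d=\dist(x,\proj\Gamma)>0$ and $X\in\Gamma$. Differentiating the sum and using $\sum_L\chi_L=1$, we find
\[
|D^l(\varphi-u_X)(x)|\leq C_l\,\eps_0\big(d^{\,l_*-l}+|x-\proj X|^{l_*-l}\big).
\]
For $l\leq k$ this shows that $\varphi\in C^k$, that its $k$-jet at $\proj X$ is that of $u_X$, and that $|D^k\varphi(x)-D^k\varphi(\proj X)|\leq C\eps_0|x-\proj X|^\vartheta$. For $l=k+1$ it gives $|D^{k+1}\varphi|\leq C\eps_0d^{\,\vartheta-1}$. These bounds imply the H\"older estimate.
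\end{proof}

\section{The $L^1$-estimate}\label{s:L1}

In this section we assume (S), and we set $v:=\bar y-u$ and $L:=L_u$. We first show that $v$ solves the linearized system up to a cubic error.

\begin{lemma}\label{l:linear}
The function $v$ satisfies $\|v\|_{BV(B_{1-\sigma})}\prec\eps$. There is a linear functional $\mathcal R$ on $C^2(\overline B_{1-\sigma},\R^n)$, of norm $\prec\delta\eps^2$, such that $\int v\cdot L\psi=\mathcal R(\psi)$ for all $\psi\in C_c^\infty(B_{1-\sigma},\R^n)$.
\end{lemma}

\begin{proof}
We use $i,j$ for horizontal indices and $a$ for vertical ones. Let $\xi^a_i$ be the value on $\vec T$ of the form $dx^1\wedge\dots\wedge dx^m$ with $dx^i$ replaced by $dy^a$. If $\vec T$ orients the graph of a matrix $q$, then
\[
J=1/F(q),\qquad\xi=Jq,\qquad P_{ij}=g^{ij}(q),\qquad P_{ia}=J\,DF(q)^a_i=g^{ij}(q)\,q^a_j.
\]
Set $p=Du(x)$ and $\zeta=\xi-Jp$. Let $\tilde\theta$ be the distance of $\vec T$ from the unit $m$-vector orienting the graph of $p$. Then $|\zeta|\leq C\tilde\theta\leq C(\theta+|N|)$, so $\int_{\cyl_{1-\sigma}}\tilde\theta^2\dT\prec\eps^2$.

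Since $\de T=0$, for every compactly supported $C^1$ matrix field $\Phi(x)$ we have
\begin{equation}\label{e:stokes}
Q\int v\cdot\dv\Phi\,dx=\int w\cdot\dv\Phi\;J\dT=-\int\Phi:\zeta\dT.
\end{equation}
Together with \eqref{e:slice}, this gives the $BV$ bound.

Let $\mathsf a^{ij}=F(p)g^{ij}(p)$. The coordinates $x_i$ are harmonic on $M$, so $\de_j\mathsf a^{ij}=0$. Define
\[
(R_1)^a_i=P_{ia}-J\,DF(p)^a_i-\big(D^2F(p)\zeta\big)^a_i,\qquad
(R_2)^a_i=P_{ia}-P_{ij}p^a_j-\mathsf a^{ij}\zeta^a_j.
\]
These are smooth functions of $(\vec T,p)$. By the formulas above, both vanish to second order where $\tilde\theta=0$. For $p=0$ both equal $P_{ia}-\xi^a_i$, whatever $\vec T$ is. Hence
\begin{equation}\label{e:cancel}
|R_1-R_2|\leq C\delta\tilde\theta^2,\qquad|P_{ij}-J\mathsf a^{ij}|\leq C(\delta\tilde\theta+\tilde\theta^2).
\end{equation}
The second inequality holds because $g^{ij}$ and $F$ are even functions.

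Test the first variation of $T$ with the field $(0,\psi(x))$. Using $\dv DF(Du)=0$ and \eqref{e:stokes}, we get
\[
0=\int P_{ia}\,\de_i\psi^a\dT=-Q\int v\cdot L\psi\,dx+\int R_1:D\psi\dT.
\]
Next test it with the horizontal field $(w^a\nabla\psi^a,0)$. Applying \eqref{e:stokes} with $\Phi^a_j=\mathsf a^{ij}\de_i\psi^a$, we get
\[
0=\int\big[(P_{ia}-P_{ij}p^a_j)\,\de_i\psi^a+w^aP_{ij}\de_{ij}\psi^a\big]\dT
=\int\big[R_2:D\psi+w^a(P_{ij}-J\mathsf a^{ij})\de_{ij}\psi^a\big]\dT.
\]
Subtracting the two identities gives $\int v\cdot L\psi=\mathcal R(\psi)$, where
\[
\mathcal R(\psi):=\frac1Q\int_{\cyl_{1-\sigma}}\big[(R_1-R_2):D\psi-w^a(P_{ij}-J\mathsf a^{ij})\de_{ij}\psi^a\big]\dT.
\]
The bound on $\mathcal R$ follows from \eqref{e:cancel} and $\sup|w|\prec\eps\leq\delta$.
\end{proof}

\begin{propos}\label{p:step}
There is a minimal $u'$ on $B_{1-\sigma}$ with
\[
\|u'-u\|_{C^{3,1/2}(B_{1-\sigma})}\prec\eps,\qquad\|\bar y-u'\|_{L^1(B_{1-\sigma})}\prec\delta\eps^2.
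\]
\end{propos}

\begin{proof}
Let $\Omega=B_{1-\sigma/4}$, and let $\mathcal R$ be the functional of Lemma \ref{l:linear} on $\Omega$. For $g\in C^{0,\kappa}(\overline\Omega)$ let $\psi_g$ solve $L\psi_g=g$ with zero boundary values. By the Schauder estimates, $z(g):=\mathcal R(\psi_g)$ defines a distribution with $|z(g)|\prec\delta\eps^2\|g\|_{C^{0,\kappa}}$. The distribution $f:=v-z$ solves $Lf=0$ in $\Omega$. Lemma \ref{l:classical}(i) gives $\|f\|_{C^{3,1/2}(B_{1-\sigma/2})}\prec\eps$. This is ($I_1$).

For ($I_2$), set $\mathcal E(p,q)=DF(p+q)-DF(p)-D^2F(p)q$. We solve
\[
Lf'=-\dv\mathcal E(Du,Df+Df')\quad\text{in }B_{1-\sigma/2},\qquad f'=0\quad\text{on }\de B_{1-\sigma/2}.
\]
Since $D^3F(0)=0$, we have $\|\mathcal E(Du,q)\|\leq C(\delta+\|q\|)\|q\|^2$ in the $C^{2,1/2}$ norm. The contraction principle therefore yields a solution with $\|f'\|_{C^{3,1/2}}\prec\delta\eps^2$. The function $u':=u+f+f'$ is minimal, and $\bar y-u'=z-f'$.

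Let $g$ be supported in $B_{1-\sigma}$, with $|g|\leq1$, and let $g'$ be its mollification at scale $\eps^2$. The $BV$ bound gives $|\int(\bar y-u')\cdot(g-g')|\prec\eps^3$. Since $\|g'\|_{C^{0,\kappa}}\leq C\eps^{-2\kappa}$, we also have $|\int(\bar y-u')\cdot g'|\prec\delta\eps^2$. Taking the supremum over $g$ concludes the proof.
\end{proof}

The distance of $T$ from a well centered graph is controlled by the separation.

\begin{lemma}\label{l:sep}
We have
\[
\int_{\cyl_{1-\sigma}}|w|^2\dT\leq Cs(1)^2+C\eps^{-C_0\kappa}\big(\eps\,\|\bar y-u\|_{L^1(B_{1-\sigma})}+\eps^4\big).
\]
\end{lemma}

\begin{proof}
Note that $1\leq2|J|+C\tilde\theta^2$ and $|J|-J\leq C\tilde\theta^2$. By the first inequality and the coarea formula, it suffices to estimate $\int\sum_i|k_i||y_i-u(x)|^2dx$; the rest is $\prec\eps^4$.

By the second inequality, $\int(\sum_i|k_i|-Q)\,dx\prec\eps^2$. If some $k_i$ is negative, then $\sum_i|k_i|\geq Q+2$. So the slices with a negative multiplicity have total mass $\prec\eps^2$, and they contribute $\prec\eps^4$.

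On the other slices $\bar y(x)$ is a convex combination of the $y_i$. Hence $|y_i-u|\leq s(1)+|\bar y-u|$ and $|\bar y-u|\leq\sup|w|\prec\eps$. The lemma follows.
\end{proof}

\section{The frequency function}

We continue to assume (S). On $M$ define
\[
V=\nabla\frac{|x|^2}2,\qquad\mu=\frac{|V|^2}{|x|^2},\qquad Z=\frac V\mu,\qquad W=(r^2-|x|^2)_+,
\]
with $\mu=1$ at $x=0$. The weight $\mu$ is that of Garofalo and Lin \cite{GL}. Polynomial cutoffs such as the powers of $W$ are used in \cite{Ku,OA2}. In the coordinates $x$ the metric of $M$ is $\Id+O(\delta^2)$ in $C^1$. Therefore
\[
|\mu-1|+|x||\nabla\mu|+|\dv V-m|+|\nabla Z-\Id|\leq C\delta^2.
\]
Where $W>0$ we also have $\nabla W=-2V$ and $Z\cdot V=r^2-W$. For $1/2\leq r\leq1-\sigma$ set
\begin{align*}
\bH&=\int\mu|N|^2W^2\dT,&\bD&=\int|E|^2W^3\dT,\\
\bK&=\int\mu\,(N\cdot EZ)\,W^2\dT,&\bG&=\int\mu|EZ|^2W^2\dT.
\end{align*}
The scale-invariant \emph{height} and \emph{frequency} are
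\[
h(u,r):=\big(r^{-m-6}\bH\big)^{1/2},\qquad\lambda(u,r):=\frac{\bD}{6\bH}\geq0.
\]

\begin{propos}\label{p:freq}
If $h(u,r)\geq\eps^{1+\gamma/10}$, then
\[
\big|r\,\de_r\log h-(\lambda-1)\big|\leq C\delta^{\gamma/2},\qquad r\,\de_r\log(1+\lambda)\geq-C\delta^{\gamma/2}.
\]
\end{propos}

\begin{proof}
We denote by $\mathrm{Err}$ any quantity whose modulus is $\prec\eps^{2+\gamma}$. By Proposition \ref{p:tilt}, this includes the integrals of $\theta^4$ and of $|N|(\theta^2+|N|^2)$.

For a $C^1$ tangent field $Y$ on $M$, let $\tilde Y=(\Id-A_N)Y$ be its horizontal lift. The following computation is also made in \cite[Section 2]{OA1}. For $e$ tangent and $\nu$ normal to $M$, with $e'=(\Id-A_N)^{-1}e$,
\[
D\tilde Y\,\nu=-A_\nu Y,\qquad D\tilde Y\,e=(\Id-A_N)\nabla_{e'}Y-(\nabla_{e'}A)_NY+\II\big(e',(\Id-A_N)Y\big).
\]
We compute $\tr(P\,D\tilde Y)$. The map $e\mapsto(\Id-A_N)\nabla_{e'}Y$ has trace $\dv Y$. The map $e\mapsto(\nabla_eA)_NY$ has trace zero, by the Codazzi equations and minimality. The two off-diagonal blocks contribute $\mp\sum_iEe_i\cdot\II(e_i,Y)$, up to $O(\delta^2|N|\theta|Y|)$, and so they cancel to this order. Thus
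\begin{equation}\label{e:lift}
\dv_T\tilde Y=\dv Y-\tr(S\nabla Y)+O\big(\delta^2|N|(\theta+|N|)|Y|\big)+O\big(|N|\theta^2(|Y|+|\nabla Y|)\big).
\end{equation}

We now use three variations. First we test with $W^3N$. By \eqref{e:theta} and \eqref{e:divN},
\begin{equation}\label{e:outer}
\bD=6\bK+O(\delta^2\bH)+\mathrm{Err}.
\end{equation}

Second we test with $|N|^2\tilde Y$, where $Y=W^2V$. We have
\[
\dv Y=(m+4+O(\delta^2))\mu W^2-4r^2\mu W,\qquad r\bH'=4r^2\int\mu|N|^2W\dT.
\]
Hence \eqref{e:lift} gives
\begin{equation}\label{e:H}
r\bH'=(m+4)\bH+2\bK+O(\delta^2\bH)+\mathrm{Err}.
\end{equation}

Third, let $Y$ have compact support. Stationarity gives $\int\dv_T\tilde Y\dT=0$. Since $\p_\#T=Q\cur M$, we also have $\int\dv Y\,\langle\vec T,\p^*\mathrm{vol}_M\rangle\dT=0$. We subtract these identities and use \eqref{e:lift}, \eqref{e:jac} and \eqref{e:theta}. For $Y$ bounded in $C^1$ we obtain
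\[
\int\Big(\frac{|E|^2}2\dv Y-\tr(E^TE\,\nabla Y)\Big)\dT=O\Big(\delta^2\!\int\big(|N|^2(|Y|+|\nabla Y|)+|E|^2|Y|\big)\dT\Big)+\mathrm{Err}.
\]
We take $Y=W^3Z$. This field is Lipschitz, and $C^1$ except over $x=0$, so it is admissible by mollification. Indeed, on the fiber $\{\hat x=0\}$ we have $\theta^2=2$ almost everywhere, and the contribution of this fiber goes into $\mathrm{Err}$. Now
\begin{gather*}
\dv Y=(m+6+O(\delta^2))W^3-6r^2W^2,\qquad r\bD'=6r^2\int|E|^2W^2\dT,\\
\tr(E^TE\,\nabla Y)=(1+O(\delta^2))|E|^2W^3-6\mu|EZ|^2W^2.
\end{gather*}
Therefore
\begin{equation}\label{e:D}
r\bD'=(m+4)\bD+12\bG+O\big(\delta^2(\bD+\bH)\big)+\mathrm{Err}.
\end{equation}

By hypothesis $|\mathrm{Err}|\leq C\eps^{\gamma/2}\bH\leq C\delta^{\gamma/2}\bH$. The first claim follows from \eqref{e:outer} and \eqref{e:H}. Equation \eqref{e:outer} also gives $|\bK|\leq C(1+\lambda)\bH$. Combining \eqref{e:outer}, \eqref{e:H} and \eqref{e:D}, we get
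\[
r\lambda'=2\,\frac{\bG\bH-\bK^2}{\bH^2}+O\big(\delta^{\gamma/2}(1+\lambda)\big).
\]
Since $\bK^2\leq\bG\bH$, the second claim follows.
\end{proof}

We also need to replace the reference graph by a nearby one.

\begin{lemma}\label{l:jump}
Assume $h(u,r)\geq\eps^{1+\gamma/10}$. Let $u'$ be defined on $B_{r+\sigma}$, with $\|u-u'\|_{C^1}\leq\eps^{3/2}$ and $\|D^2u'\|_{C^0}\leq C\delta$. Then
\[
\Big|\log\frac{h(u',r)}{h(u,r)}\Big|+\Big|\log\frac{1+\lambda(u',r)}{1+\lambda(u,r)}\Big|\leq C\eps^{1/4}.
\]
\end{lemma}

\begin{proof}
The point $\hat x$ solves $\hat x=x+Du(\hat x)^T(y-u(\hat x))$, and the right hand side is a contraction in $\hat x$. Hence, when $u$ is replaced by $u'$, the quantities $\hat x$, $N$, $|E|$ and $W$ change by at most $C\eps^{3/2}$.

The weight $\mu$ changes by at most $C\eps^{3/4}$ outside $\{|\hat x|\leq\eps^{3/4}\}$, and this set has mass at most $C\eps^{3m/4}$. By Proposition \ref{p:tilt}, $\bH$ and $\bD$ therefore change by $\prec\eps^{5/2}$. The lemma follows, since $\bH\geq c\,\eps^{2+\gamma/5}$.
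\end{proof}

\section{Proof of Proposition \ref{p:main}}\label{s:proof}

We return to the original scale. For $v:B_R\to\R^n$, let $[v]_R$ be the $C^{1,1/2}(B_1)$ norm of the Hessian of $R^{-1}v(R\,\cdot)$, and set
\[
\be(v,R):=\Big(R^{-m-2}\int_{\cyl_R}|y-v(x)|^2\dT\Big)^{1/2},\qquad\ba(v,R):=R^{-m-1}\int_{B_R}|\bar y-v|.
\]
Note that $[v]_{R'}\leq(R'/R)[v]_R$ for $R'\leq R$. Suppose that $v$ is minimal, $[v]_R\leq\delta(R)$ and $\be(v,R)\leq\eps\leq\delta(R)$. Then (S) holds at scale $R$, with $\delta=\delta(R)$.

Since $\kappa\ll\beta$, every loss hidden in $\prec$ is smaller than $\eps^{-\beta/100}$. In each application below, the margin $\sigma=\eps^\kappa$ is much smaller than the step $\tau$.

\subsection{The initial iteration}
Set $u_0=0$, $r_0=1/2$, $d_0=\eps_0^{1-\beta}$ and
\[
d_{j+1}=d_j^{1+\beta/10},\qquad\tau_j=d_j^{\kappa/10},\qquad r_{j+1}=(1-6\tau_j)r_j.
\]
For $\eps_0$ small we have $r_j>2/5$ for all $j$, and $\be(u_0,r_0)\leq d_0$. As long as $\be(u_j,r_j)\leq d_j$, Proposition \ref{p:step} with $\eps=d_j$ gives a minimal $u_{j+1}$ on $B_{(1-\tau_j)r_j}$. The increments $u_{j+1}-u_j$ are $\prec d_j$ in $C^{3,1/2}$. Their sum is much smaller than $\delta(2/5)$, so the flatness required in (S) persists.

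If the iteration never stops, the $u_j$ converge on $B_{2/5}$ to a minimal $u$ with $\be(u,2/5)=0$. The constancy theorem gives (A).

Otherwise let $j$ be the first index with $\be(u_{j+1},r_{j+1})>d_{j+1}$. Write $d=d_j$, $v_0=u_{j+1}$ and $R_*=(1-\tau_j)r_j$. Then
\begin{equation}\label{e:start1}
\be(v_0,R_*)\prec d,\qquad\ba(v_0,R_*)\prec\delta(R_*)\,d^2.
\end{equation}
For $r\in[(1-5\tau_j)r_j,(1-2\tau_j)r_j]$ we have $W\geq c\tau_j$ on $\supp T\cap\cyl_{r_{j+1}}$. Hence, on this interval,
\begin{equation}\label{e:start2}
d^{1+\beta/5}\leq h(v_0,r)\leq d^{1-\beta/10}.
\end{equation}
So Proposition \ref{p:freq} applies there, at scale $R_*$ and with $\eps=d^{1-\beta/10}$. Integrating its first inequality, we find a radius $\rho_0$ in the interval with
\begin{equation}\label{e:start3}
\lambda(v_0,\rho_0)\leq C\tau_j^{-1}\log(1/d)\leq h(v_0,\rho_0)^{-\kappa/6}.
\end{equation}

\subsection{The inductive step}

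\begin{definition}
Let $0<h\leq\eps_0^{1/2}$, $\tau:=h^{\kappa/2}$ and $R:=\rho\,e^{\tau/2}\leq1/2$. The triple $(v,\rho,h)$ is \emph{admissible} if $v$ is minimal on $B_R$ and
\begin{gather}
[v]_R\leq\delta(R),\qquad\be(v,R)\leq h^{1-\beta},\qquad\ba(v,R)\leq\delta(R)\,h^{2-3\beta},\label{e:adm1}\\
h(v,\rho)=h,\qquad\lambda(v,\rho)\leq h^{-\kappa/4}.\label{e:adm2}
\end{gather}
\end{definition}

By \eqref{e:start1}--\eqref{e:start3}, the triple $(v_0,\rho_0,h_0)$ with $h_0:=h(v_0,\rho_0)$ is admissible.

Let $(v,\rho,h)$ be admissible. Lemma \ref{l:sep}, with $\eps=h^{1-\beta}$ and $\delta=\delta_0$, gives $h^2\leq Cs(R)^2+h^{3-5\beta}$. Hence
\begin{equation}\label{e:hs}
h\leq Cs(R)\leq C\eps_0R^\alpha.
\end{equation}
In particular (S) holds at scale $R$ with $\eps=h^{1-\beta}$ and $\delta=\delta(R)$.

Set $\rho'=\rho\,e^{-\tau}$ and let $r$ decrease from $\rho$ to $\rho'$. As long as $h(v,r)\geq h/2$, Proposition \ref{p:freq} applies. It gives $1+\lambda(v,r)\leq2(1+\lambda(v,\rho))$, and therefore
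\[
\big|\log(h(v,r)/h)\big|\leq C\tau h^{-\kappa/4}=Ch^{\kappa/4}.
\]
By continuity, Proposition \ref{p:freq} applies on the whole of $[\rho',\rho]$.

We now recenter. On $\supp T\cap\cyl_{\rho e^{-\tau/8}}$ the weight $W$ of radius $\rho$ is at least $c\tau\rho^2$. So $\be(v,\rho e^{-\tau/8})\leq Ch/\tau$. Proposition \ref{p:step} at this scale, with $\eps=Ch/\tau$, gives a minimal $v'$ on $B_{\rho e^{-\tau/4}}$. The rescaled $C^{3,1/2}$ norm of $v'-v$ is $\prec h$, and
\begin{equation}\label{e:new}
\be(v',\rho e^{-\tau/4})\prec h,\qquad\ba(v',\rho e^{-\tau/4})\prec\delta(R)h^2.
\end{equation}

By \eqref{e:adm1} and \eqref{e:new}, the rescaled $L^1$ distance between $v$ and $v'$ is at most $Ch^{2-3\beta}$. By Lemma \ref{l:classical}(i), their rescaled $C^1$ distance on $B_{\rho e^{-\tau/2}}$ is then $\prec h^{2-3\beta}$. So Lemma \ref{l:jump} applies at the radius $\rho'$, with $\eps=h^{1-\beta}$. When $v$ is replaced by $v'$, both $\log h(\cdot,\rho')$ and $\log(1+\lambda(\cdot,\rho'))$ change by at most
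\begin{equation}\label{e:jump}
C\eps^{1/4}\leq\tau\,\delta(R)^{\gamma/2}.
\end{equation}

In particular $h':=h(v',\rho')\in[h/2,2h]$. The radius $R'$ associated with $(\rho',h')$ satisfies $R'\leq\rho e^{-\tau/4}$ and $e^{-2\tau}\leq R'/R\leq e^{-\tau/2}$. The last two conditions of \eqref{e:adm1} for $(v',\rho',h')$ follow from \eqref{e:new}. For the first one we use \eqref{e:hs} and $\alpha\leq1$:
\[
[v']_{R'}\leq\frac{R'}R\,\delta(R)+\tau h^{1-\beta}\leq\Big(1-\frac{\beta\tau}2\Big)\delta(R')+C\tau\eps_0^\beta\,\delta(R')\leq\delta(R').
\]
Thus $(v',\rho',h')$ is admissible, except possibly for the bound on its frequency.

\subsection{Conclusion}
Suppose that we have constructed admissible triples $(v_i,\rho_i,h_i)$ for $i\leq k$, with associated $\tau_i$ and $R_i$. The previous step produces the next triple. Set $z_i=\log(1/\rho_i)$, so that $z_{i+1}-z_i=\tau_i$. Define
\[
h(z):=h(v_i,e^{-z}),\qquad\lambda(z):=\lambda(v_i,e^{-z})\qquad\text{for }z\in[z_i,z_{i+1}).
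\]
We add up the errors of Proposition \ref{p:freq} and the jumps \eqref{e:jump}. Comparison with an integral gives $\sum_{i\geq l}\tau_i\delta(R_i)^{\gamma/2}\leq C\delta(\rho_l)^{\gamma/2}$. Hence, with $\Omega(z):=C\delta(e^{-z})^{\gamma/2}\leq\log2$,
\begin{gather}
1+\lambda(z')\leq e^{\Omega(z)}(1+\lambda(z))\qquad\text{for }z_0\leq z\leq z'\leq z_{k+1},\label{e:mono}\\
\Big|\log\frac{h(z)}{h_0}+\int_{z_0}^z(\lambda-1)\Big|\leq\Omega(z_0)\qquad\text{for }z_0\leq z\leq z_{k+1}.\label{e:logh}
\end{gather}

We check the missing bound $\lambda(z_{k+1})\leq h_{k+1}^{-\kappa/4}$. It is trivial if $\lambda(z_{k+1})\leq9$. Otherwise $\lambda\geq1$ on $[z_0,z_{k+1}]$ by \eqref{e:mono}, and so $h_{k+1}\leq2h_0$ by \eqref{e:logh}. Then \eqref{e:mono} and \eqref{e:start3} give
\[
\lambda(z_{k+1})\leq4h_0^{-\kappa/6}\leq h_{k+1}^{-\kappa/4}.
\]
So the construction never stops. Since $\lambda$ is bounded, \eqref{e:logh} bounds $h$, and hence the steps $\tau_i$, from below on bounded intervals. Therefore $z_i\to\infty$.

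It remains to produce the convex function. Let
\[
\Lambda(z):=\inf_{z_0\leq z'\leq z}e^{\Omega(z')}(1+\lambda(z')).
\]
This function is nonincreasing, and $1+\lambda\leq\Lambda\leq e^{\Omega}(1+\lambda)$ by \eqref{e:mono}. We change variables and define $\Psi$ by
\[
t(z):=\int_{z_0}^z\frac{1+\lambda}\Lambda,\qquad\Psi(t(z)):=\log h_0+2t(z)-\int_{z_0}^z(1+\lambda).
\]
Then $0\leq z-z_0-t(z)\leq\int_{z_0}^\infty\Omega\leq1/10$. The derivative $d\Psi/dt=2-\Lambda$ is nondecreasing, so $\Psi$ is convex. By \eqref{e:logh}, $|\log h(z)-\Psi(t(z))|\leq C$.

Given $t=t(z)$ and $r=e^{-t}$, choose $i$ with $z\in[z_i,z_{i+1})$. Since $\rho_0\in[2/5,1/2]$, we have $r/3\leq\rho_i\leq R_i\leq r$. Moreover $h_i$ is comparable to $e^{\Psi(t)}$. We take the restriction of $v_i$ to $B_{r/4}$ as the function required in (B).

The $C^{3,1/2}$ bound and \eqref{e:B2} follow from \eqref{e:adm1}. The first inequality in \eqref{e:B1} follows from \eqref{e:hs}. Finally $\be(v_i,\frac9{10}\rho_i)\leq Ch_i$, so Proposition \ref{p:tilt} at this scale, with $\tau=1/10$, gives the second inequality in \eqref{e:B1}. \qed

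\appendix
\section{Height and tilt estimates}

We prove Proposition \ref{p:tilt}. The height bound and the unoriented tilt bound relative to a minimal surface are those of \cite{BDF}. The competitor used for the oriented tilt is modeled on that of Hardt and Simon \cite{HS}.

\subsection{The height bound}
Let $X\in\supp T\cap\cyl_{1-\sigma/20}$, and set $d=|w(X)|$ and $\rho=\frac14\min\{d,\sigma/10\}$. On $\bB_\rho(X)$ we have $|w|\geq d/2$. The lower density bound gives $d^2\rho^m\leq C\eps^2$. Since $\kappa$ is small, it follows that
\[
d\leq C\eps^{2/(m+2)}\leq\sigma/100.
\]
In particular $\hat x\in B_1$, so $M$ is minimal at $\p(X)$.

By \eqref{e:divN},
\begin{equation}\label{e:sub}
\Delta_T\frac{|N|^2}2=\dv_TN\geq\frac12\tr S-C|N|^2.
\end{equation}
Thus $e^{Ct}|N|^2$ is subharmonic on the stationary varifold $T\times\R$, where $t$ is the additional variable. The mean value inequality \cite[Section 17]{Sim}, on balls of radius $\tau/2$, gives the height bound.

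\subsection{The quadratic tilt bound}
Suppose that $B_{\rho+4\tau}(x_0)\subset B_{1-\sigma/10}$, and that $|N|<\tau$ on $\supp T\cap\cyl_{1-\sigma/10}$. We claim that
\begin{equation}\label{e:cacc}
\int_{\cyl_\rho(x_0)}\theta^2\dT\leq C\tau^{-2}\int_{\cyl_{\rho+4\tau}(x_0)}|N|^2\dT.
\end{equation}
With $x_0=0$, and $\tau/10$ in place of $\tau$, this gives the second estimate of the proposition.

Let $U_k$ be the part of $\supp T\cap\cyl_{1-\sigma/10}$ where $|\hat x-x_0|<\rho+k\tau$. Test the first variation with $N$ times the square of a cutoff on $M$. Using \eqref{e:sub} and $|E|^2\leq\tr S$, we get
\begin{equation}\label{e:unor}
\int_{U_2}\tr S\dT\leq C\tau^{-2}\int_{U_3}|N|^2\dT.
\end{equation}

Next choose $\chi:M\to[0,1]$ with $|\nabla\chi|\leq C/\tau$, equal to $0$ on $\p(U_1)$ and equal to $1$ near $\{|x-x_0|\geq\rho+2\tau\}$. Consider the map $\Theta(X)=\p(X)+\chi N$. Its differential is
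\[
D\Theta=\big(P_M+\chi(\Id-P_M)\big)+\big((1-\chi)A_NP_M+N\otimes\nabla\chi\big)+O(\tau^{-2}|N|^2).
\]
The first summand has norm at most $1$. The square of the Jacobian $J_T\Theta$ is a polynomial in $D\Theta$ and $P$. Its linear term in the second summand vanishes when $P=P_M$, because $\tr A_N=0$. Therefore
\[
J_T\Theta\leq\frac{1+(J_T\Theta)^2}2\leq1+C\tau^{-1}|N||P-P_M|+C\tau^{-2}|N|^2\leq1+C\big(\tr S+\tau^{-2}|N|^2\big).
\]

On $U_1$ we have $\Theta=\p$. Since $\p_\#T=Q\cur M$, the image of this part of $T$ has mass $\int_{U_1}\langle\vec T,\p^*\mathrm{vol}_M\rangle\dT$. Comparing $T$ with its image under $\Theta$ on $U_2$, we obtain
\[
\int_{U_1}\big(1-\langle\vec T,\p^*\mathrm{vol}_M\rangle\big)\dT\leq\int_{U_2\setminus U_1}(J_T\Theta-1)\dT.
\]
Together with \eqref{e:jac} and \eqref{e:unor}, this proves \eqref{e:cacc}.

\subsection{The quartic tilt bound}
Let $\rho=\eps^{1-\gamma_0/4}$, so that $\sup|N|\ll\rho\ll\sigma$ on $\supp T\cap\cyl_{1-\sigma/10}$. Choose a maximal $\rho$-separated set $\{X_i\}$ in $\supp T\cap\cyl_{1-\sigma}$. It has at most $C\rho^{-m}$ points, and the balls $\bB_{16\rho}(X_i)$ have bounded overlap. Set
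\[
\mathrm{Ex}_i:=\rho^{-m}\int_{\bB_{16\rho}(X_i)}\theta^2\dT.
\]
By \eqref{e:cacc} and the height bound,
\[
\mathrm{Ex}_i\prec\frac{\eps^2}{\rho^2}=\eps^{\gamma_0/2},\qquad\sum_i\rho^m\,\mathrm{Ex}_i\prec\eps^2.
\]

Let $\pi_i$ be the tangent plane to $M$ at $\p(X_i)$. In $\bB_{16\rho}(X_i)$ the support of $T$ is at distance $\ll\rho$ from $X_i+\pi_i$, and $|\vec M-\vec\pi_i|\leq C\rho$. Consider the part of $T$ in this ball which lies in the cylinder of radius $8\rho$ over $\pi_i$. It has no boundary in the cylinder, it projects with multiplicity $Q$, and its excess is at most $C(\mathrm{Ex}_i+\rho^2)$. By \eqref{e:flat4},
\[
\int_{\bB_\rho(X_i)}\theta^4\dT\leq C\rho^m\big(\mathrm{Ex}_i^{1+\gamma_0}+\rho^{2+2\gamma_0}\big).
\]
Summing over $i$, we conclude that
\[
\int_{\cyl_{1-\sigma}}\theta^4\dT\prec\eps^{2+\gamma_0^2/2}+\rho^{2+2\gamma_0}\leq2\,\eps^{2+\gamma_0^2/2}.
\]
This is the third estimate, with $\gamma=\gamma_0^2/2$. \qed

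\end{document}
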